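\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cW}{\mathcal W}
\newcommand{\fB}{\mathfrak B}

\title[The sharp modulus in the Liv\v{s}ic theorem]{The sharp modulus of continuity in the Liv\v{s}ic theorem for diffeomorphism cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider H\"older cocycles of $C^1$ diffeomorphisms of a closed manifold $N$ over a hyperbolic system, with derivatives having modulus of continuity $\omega$ along $N$. For $\dim N\ge2$, we show that trivial periodic data guarantee a continuous solution of the cohomological equation if and only if
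$\int_1^\infty -\log\omega(e^{-s})\,s^{-2}\,ds=\infty$.
Under a mild further assumption on $\omega$, the solution takes values in $\Diff^1(N)$. Previously $\omega$ had to be H\"older. We find the same threshold for matrix and Banach algebra cocycles. On the circle a continuous solution always exists, and the Dini condition is the exact threshold for a $C^1$ solution. The examples disprove a conjecture of Kocsard and Potrie.
\end{abstract}
\maketitle

\section{Introduction}

Let $f\colon M\to M$ be a hyperbolic homeomorphism, such as a transitive Anosov diffeomorphism or a transitive subshift of finite type (see Section~\ref{s:prelim}). A \emph{cocycle} is a continuous map $A$ from $M$ to a topological group. We write $A^0(x)=\id$, $A^n(x)=A(f^{n-1}x)\cdots A(x)$ and $A^{-n}(x)=A^n(f^{-n}x)^{-1}$. The Liv\v{s}ic problem asks whether the periodic orbit condition
\begin{equation}\tag{P}\label{P}
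A^n(p)=\id\quad\text{whenever } f^np=p
\end{equation}
implies that there is a continuous solution $u$ of
\begin{equation}\tag{E}\label{E}
A(x)=u(fx)\,u(x)^{-1}.
\end{equation}

\subsection*{Previous results}
For H\"older cocycles the answer is positive in $\R$ (Liv\v{s}ic \cite{L}), in matrix groups (Kalinin \cite{K}), and in Banach algebras (Grabarnik and Guysinsky \cite{GG}). In $\R$ the Dini condition suffices, and Jenkinson and Zhao \cite{JZ} showed that it is sharp. Kalinin's main tool is periodic approximation of Lyapunov exponents. This fails for some continuous cocycles (Bochi \cite{B}), but holds if invariant holonomies are assumed to exist \cite{BLR}.

Kocsard and Potrie \cite{KP} obtained the first results for diffeomorphism groups without a localization hypothesis. They treated circle diffeomorphisms and area-preserving $C^{1+\beta}$ surface diffeomorphisms, and conjectured that their $C^1$ result for the circle holds in every dimension. They asked whether \eqref{P} forces a H\"older $\Diff^1(N)$-cocycle to be dominated (Question 5.1), and whether the Liv\v{s}ic theorem fails in some complete metric group (Question 5.2).

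The best known result in arbitrary dimension is due to Avila, Kocsard and Liu \cite{AKL}: the Liv\v{s}ic theorem holds for H\"older cocycles in $\Diff^{1+\beta}(N)$, $\beta>0$. See \cite{S} for a recent account.

\subsection*{New results}
Let $N$ be a closed connected smooth manifold of dimension $\nu\ge1$, embedded in a Euclidean space. For a $C^1$ map $g\colon N\to N$, we regard $Dg(y)$ as a square matrix by precomposing it with the orthogonal projection onto $T_yN$. Put
\[
d_0(g,h)=\sup_y|g(y)-h(y)|,\qquad d_1(g,h)=d_0(g,h)+\sup_y\|Dg(y)-Dh(y)\|.
\]

A \emph{modulus} is a nonzero continuous concave nondecreasing function $\omega$ on $[0,\infty)$ with $\omega(0)=0$. Let $0<\alpha\le1$. A cocycle $A\colon M\to\Diff^1(N)$ is \emph{of class $(\alpha,\omega)$} if
\[
d_1(A(x),A(x'))\le C\,d(x,x')^\alpha,\qquad \|DA(x)(y)-DA(x)(y')\|\le C\,\omega(|y-y'|).
\]
By compactness, every $\alpha$-H\"older cocycle in $\Diff^1(N)$ is of class $(\alpha,\omega)$ for some $\omega$.

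The modulus is \emph{Dini} if $\Omega(t)=\int_0^t\omega(r)\,dr/r$ is finite. In that case $\Omega$ is a modulus and $\Omega\ge\omega$. Our main condition has the same form as the Denjoy--Carleman condition for quasi-analyticity:
\begin{equation}\tag{Q}\label{Q}
\int_1^\infty\frac{-\log\omega(e^{-s})}{s^2}\,ds=+\infty .
\end{equation}

\begin{main}\label{A}
Let $f$ be hyperbolic, and let $A$ be of class $(\alpha,\omega)$ and satisfy \eqref{P}.
\begin{enumerate}
\item Suppose that $\omega$ satisfies \eqref{Q}, or that $\dim N=1$. Then
\begin{equation}\label{subexp}
\lim_{n\to\pm\infty}\frac1{|n|}\log\sup_{x,y}\|DA^n(x)(y)\|=0,
\end{equation}
and \eqref{E} has a solution $u\colon M\to\Homeo(N)$ that is $\alpha$-H\"older for $d_0$.
\item Suppose that $\omega$ is Dini, and that either $\Omega$ satisfies \eqref{Q} or $\dim N=1$. Then \eqref{E} has a solution $u\colon M\to\Diff^1(N)$ with $d_1(u(x),u(x'))\le C\,\Omega(d(x,x')^\alpha)$.
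\end{enumerate}
\end{main}

Say that $f$ \emph{has a horseshoe} if there are $q\ge12$ and a compact set $\Lambda=f^q\Lambda$ such that $\Lambda,\dots,f^{q-1}\Lambda$ are disjoint and $f^q|_\Lambda$ is topologically conjugate to the full shift on four symbols. In the full $2$-shift, take the concatenations of the words $110a0b000000$ with $a,b\in\{0,1\}$. It is standard that all Anosov diffeomorphisms and all infinite transitive subshifts of finite type have horseshoes.

\begin{main}\label{Bthm}
Suppose that $\omega$ does not satisfy \eqref{Q}, that $\dim N\ge2$, and that $f$ is hyperbolic and has a horseshoe. Then there is a cocycle $A$ of class $(1,\omega)$ satisfying \eqref{P} for which \eqref{E} has no continuous solution $u\colon M\to\Homeo(N)$. It can be chosen to preserve a given smooth volume, and to have $\lim_{n\to\infty}\frac1n\log\sup\|DA^n\|$ as large as we wish.
\end{main}

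\begin{main}\label{Cthm}
Suppose that $\omega$ is not Dini. For every $N$, including the circle, there is a cocycle of class $(1,\omega)$ over the full $2$-shift that satisfies \eqref{P}, but for which no continuous solution $u\colon M\to\Homeo(N)$ of \eqref{E} has all its values bi-Lipschitz.
\end{main}

\begin{main}\label{D}
Let $f$ be hyperbolic.
\begin{enumerate}
\item Let $\omega$ be Dini with $\Omega$ satisfying \eqref{Q}, and let $\fB$ be a unital Banach algebra. If $A\colon M\to\fB^\times$ has modulus of continuity $C\omega$ and satisfies \eqref{P}, then \eqref{E} has a solution $u\colon M\to\fB^\times$ with modulus $C'\Omega$.
\item If $\omega$ does not satisfy \eqref{Q} and $f$ has a horseshoe, then there is a cocycle $A\colon M\to\mathrm{SL}(2,\R)$ with modulus $C\omega$ that satisfies \eqref{P} and for which $\sup_x\|A^n(x)\|$ grows exponentially. In particular, \eqref{E} has no continuous solution.
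\end{enumerate}
\end{main}

Thus \eqref{Q} is the exact condition for continuous solutions when $\dim N\ge2$, and the Dini condition is the exact condition for $C^1$ solutions on the circle.

Suppose that $\omega^\theta$ is Dini for some $\theta\in(0,1)$. This holds, for example, if $\omega(t)=O(|\log t|^{-r})$ with $r>1$. Then $\Omega\le C\omega^{1-\theta}$ near $0$, so $\Omega$ satisfies \eqref{Q} if and only if $\omega$ does. For these moduli, \eqref{Q} is also the exact condition for $C^1$ solutions when $\dim N\ge2$, and for linear cocycles. For instance, take $\gamma>0$ and
\[
\omega(t)=\exp\Big(-\frac{|\log t|}{(\log|\log t|)^{\gamma}}\Big)\qquad(t\text{ small}).
\]
Each of these moduli is weaker than every H\"older modulus. In both settings the Liv\v{s}ic theorem holds for $\gamma\le1$ and fails for $\gamma>1$.

One case is left undecided. For irregular Dini moduli such that $\omega$ satisfies \eqref{Q} but $\Omega$ does not, we obtain a solution in $\Homeo(N)$, but we do not decide its differentiability when $\dim N\ge2$, nor the linear problem.

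\subsection*{Relation to \cite{KP}}
Domination bounds the growth rate of $DA^n$ in terms of $f$ alone. So Theorem~\ref{Bthm} answers Question 5.1 negatively and disproves the conjecture. Our examples are Lipschitz for the complete metric $d_1(g,h)+d_1(g^{-1},h^{-1})$, so the group $\Diff^1(N)$ answers Question 5.2.

Theorem~\ref{Cthm} also shows that the $C^1$ regularity of $u$ asserted in \cite[Theorems A and 3.1]{KP} is false without an extra hypothesis. The proof there treats $x\mapsto DA(x)(u(x)y)$ as a H\"older cocycle. For $C^1$ fibre maps it is in general only continuous. This issue does not arise for $C^{1+\beta}$ cocycles, which is the case used in \cite{AKL}. We do not rely on the theorems of either paper.

\subsection*{Methods and credit}
Comparing an orbit with a nearby periodic orbit in Lyapunov coordinates follows \cite{K} and \cite{AKL}. On the circle, the vanishing of exponents and the existence of a continuous solution are due to \cite{KP}. So is the plan of first finding a continuous solution and then solving a linear equation for its derivative.

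There are three new ingredients. Lemma~\ref{l:erg} controls Lyapunov coordinates along a whole orbit segment. Proposition~\ref{p:lin} bounds linear cocycles without ergodic theory, by an argument related to the de Bruijn--Erd\H{o}s lemma on nearly subadditive sequences \cite{dBE}. The examples realize the paperfolding recursion $W_{j+1}=W_j^{-1}R_jW_j$ inside a cocycle satisfying \eqref{P}.

\section{Preliminaries}\label{s:prelim}

Let $(M,d)$ be a compact metric space. As in \cite{AKL}, the homeomorphism $f$ is assumed to be bi-Lipschitz. We call it \emph{hyperbolic} if some point $x_*$ has a dense forward orbit and there are $c,\lambda,\delta_*>0$ with the following two properties.
\begin{itemize}
\item[(H1)] \emph{Local product structure.} There is a continuous map $(x,x')\mapsto[x,x']$, defined for $d(x,x')\le\delta_*$, with $[x,x]=x$, such that $w=[x,x']$ satisfies, for $i\ge0$,
\[
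d(f^{-i}w,f^{-i}x)\le ce^{-\lambda i}d(w,x),\qquad d(f^iw,f^ix')\le ce^{-\lambda i}d(w,x').
\]
\item[(H2)] \emph{Closing.} If $n\ge1$ and $\delta=d(x,f^nx)\le\delta_*$, there are points $p=f^np$ and $w$ such that, for $0\le i\le n$,
\[
d(f^iw,f^ip)\le c\delta e^{-\lambda i},\qquad d(f^iw,f^ix)\le c\delta e^{-\lambda(n-i)}.
\]
In particular, $d(f^ix,f^ip)\le2c\delta e^{-\lambda\min(i,n-i)}$.
\end{itemize}
These are the standard properties used in \cite{KP,AKL}. They hold for transitive Anosov diffeomorphisms, basic sets and transitive subshifts of finite type. The letter $C$ denotes constants that do not depend on the points or times involved.

\begin{lemma}\label{l:shadow}
There are $k_0,C$ such that, for all $x\in M$, $n\ge1$ and $m\ge0$, there is a point $p=f^{n'}p$ with $2m\le n'-n\le2m+k_0$ and
\[
d(f^ix,f^ip)\le Ce^{-\lambda(m+\min(i,n-i))}\qquad(0\le i\le n).
\]
The same holds for $f^{-1}$.
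\end{lemma}

\begin{proof}
Replacing $(x,n)$ by $(f^{-m}x,n+2m)$ reduces the statement to $m=0$. Choose $0<\delta\le\delta_*/3$ so that $[x,x']$ is within $\delta_*/(3c)$ of both $x$ and $x'$ whenever $d(x,x')\le\delta$.

The forward orbit of $x_*$ contains two successive finite $\delta$-dense segments. Hence there is $k_0$ such that, for all $x$ and $n$, we can find $w\in M$ and $0\le k\le k_0$ with $d(w,f^nx)\le\delta$ and $d(f^kw,x)\le\delta$. Put $x'=f^{-n}[f^nx,w]$. By (H1),
\[
d(f^ix',f^ix)\le e^{-\lambda(n-i)}\delta_*/3\quad(0\le i\le n),\qquad d(f^{n+k}x',f^kw)\le\delta_*/3.
\]
So $d(x',f^{n+k}x')\le\delta_*$, and (H2) gives $p$ with $n'=n+k$. For $f^{-1}$, read the orbit segment backwards.
\end{proof}

We normalize $\omega(1)=1$ and put $\psi(s)=-\log\omega(e^{-s})$. By concavity, $\omega(t)\ge t$ on $[0,1]$. Thus $0\le\psi(s)\le s$ for $s\ge0$, and $\psi$ is nondecreasing and unbounded. Also $\omega(Ct)\le C\omega(t)$ for $C\ge1$, and
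\begin{equation}\label{omega}
\omega(\delta)\min(1,t/\delta)\le\omega(t),\qquad \sum_{k\ge0}\omega(te^{-\lambda k})\le(1+\lambda^{-1})\,\Omega(t).
\end{equation}

In proving Theorem~\ref{A} we replace $d$ by $d^\alpha$. This preserves hyperbolicity, so we may assume $\alpha=1$. Then, with $r=d(x,x')+|y-y'|$,
\begin{equation}\label{reg}
|A^n(x)y-A^n(x')y'|\le Cr,\qquad\|DA^n(x)(y)-DA^n(x')(y')\|\le C\omega(r)\qquad(|n|\le1).
\end{equation}
For $n=-1$, this uses that $f^{-1}$ is Lipschitz and that, in charts, matrix inversion is Lipschitz on compact sets of invertible matrices. Let $L\ge1$ be a bound for $\|DA^{\pm1}\|$.

\section{Vanishing of the exponents}

\begin{lemma}\label{l:erg}
Let $F$ preserve a probability measure $\mu$. Let $\ell\ge0$ be a finite measurable function with $\ell\circ F\le\ell+1$. Let $h(n)\ge0$ be nondecreasing with $\sum h(n)/n^2=\infty$. Then, for infinitely many $n$,
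\[
\mu\Big\{z:\max_{0\le i\le n}\ell(F^iz)\le h(n)\Big\}>\frac12 .
\]
\end{lemma}

\begin{proof}
Put $\pi(s)=\mu\{s<\ell\le s+1\}$, so that $\int_\R\pi=1$. Choose $s_0$ with $\mu\{\ell>s_0\}\le1/4$. Suppose that the conclusion fails for all $n\ge n_0$. Since $h$ is unbounded, we may assume $h(n_0)\ge s_0$.

Let $n>n_0$ and $s\in[h(n-1),h(n)]$. On a set of measure at least $1/4$ we have $\ell(z)\le s$ and $\ell(F^iz)>s$ for some $1\le i\le n$. At the first such time, $s<\ell(F^iz)\le s+1$. By invariance, $n\pi(s)\ge1/4$. Therefore
\[
1\ge\sum_{n>n_0}\frac{h(n)-h(n-1)}{4n}.
\]
Summation by parts shows that this series diverges, because $\sum h(n)/(n(n+1))=\infty$. This is a contradiction.
\end{proof}

\begin{proposition}\label{p:exp}
Under the hypotheses of Theorem~\ref{A}(1), \eqref{subexp} holds.
\end{proposition}

\begin{proof}
Let $F(x,y)=(fx,A(x)y)$. For a continuous subadditive cocycle on a compact space, the uniform growth rate is the supremum of the growth rates of the ergodic measures \cite{Sch}. It therefore suffices to show that all Lyapunov exponents of $DA$ vanish for every ergodic $F$-invariant probability $\mu$. We exclude positive exponents. The argument uses only \eqref{P}, \eqref{reg} and Lemma~\ref{l:shadow}, so it also applies to the inverse cocycle and excludes negative ones.

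Suppose that $\mu$ has positive exponents, and let $\chi$ be the smallest of them. Choose $\eps>0$ so small that
\begin{equation}\label{params}
2\eps\log L+\kappa<\chi/2,\qquad\text{where }\kappa=\lambda\eps/4.
\end{equation}
Put $\eta=\min(\chi,\kappa)/4$.

\emph{Step 1: a good orbit segment.}
The Oseledets--Pesin reduction theorem \cite[Theorem S.2.10]{KH} gives measurable linear isomorphisms $\Gamma(z)\colon T_yN\to\R^\nu=E^+\oplus E^-$, for $z=(x,y)$ in an invariant set of full measure, such that
\begin{gather*}
\Gamma(Fz)\,DA(x)(y)\,\Gamma(z)^{-1}=B(z)=B^+(z)\oplus B^-(z),\\
\|B^+(z)^{-1}\|\le e^{-\chi+\eta},\qquad\|B^-(z)\|\le e^{\eta}.
\end{gather*}
Moreover, $B$ is bounded, and $\ell_0=\log\max(\|\Gamma\|,\|\Gamma^{-1}\|)$ satisfies $\ell_0(F^nz)=o(|n|)$. Here $E^+$ corresponds to the positive exponents, $E^-$ may be trivial, and we use the norm $|v|=\max(|v^+|,|v^-|)$.

The function $\ell(z)=\sup_{n\in\Z}(\ell_0(F^nz)-|n|)$ is finite, and satisfies $\ell\ge\ell_0\ge0$ and $\ell\circ F\le\ell+1$. Put $h(n)=\kappa n/3$ if $\nu=1$, and $h(n)=\psi(\kappa n)/3$ otherwise. In both cases $h(n)\le\kappa n/3$ and $\sum h(n)/n^2=\infty$; in the second case the divergence is \eqref{Q}.

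By Lemma~\ref{l:erg}, there are arbitrarily large $n$ and points $z=(x,y_0)$ such that $\Gamma_i=\Gamma(F^iz)$ satisfies
\[
\|\Gamma_i^{\pm1}\|\le e^{h(n)}\qquad(0\le i\le n).
\]
All estimates below are for large such $n$. Write $F^iz=(f^ix,y_i)$ and $B_i=B(F^iz)$.

Lemma~\ref{l:shadow} with $m=\lceil\eps n\rceil$ gives $p=f^{n'}p$ with $d(f^ix,f^ip)\le Ce^{-4\kappa n}$ for $0\le i\le n$. By \eqref{P}, $A^n(p)=A^{n-n'}(p)$. Hence
\begin{equation}\label{upper}
\sup_y\|DA^n(p)(y)\|\le CL^{2\eps n}.
\end{equation}

\emph{Step 2: charts.}
On the ball of radius $e^{-\kappa n}$ in $T_{y_i}N$, define $g_i=\exp_{y_{i+1}}^{-1}\circ A(f^ip)\circ\exp_{y_i}$. By \eqref{reg}, the smoothness of $\exp$, and $\omega(t)\ge t$,
\[
|g_i(0)|\le Ce^{-4\kappa n},\qquad\|Dg_i-DA(f^ix)(y_i)\|\le C\omega(e^{-\kappa n}).
\]
Thus $G_i=\Gamma_{i+1}\circ g_i\circ\Gamma_i^{-1}$ is defined for $|v|\le e^{-2\kappa n}$. On this ball $G_i=B_i+R_i$, where
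\[
|R_i(0)|\le e^{-3\kappa n},\qquad\|DR_i\|\le\theta_n:=Ce^{-\psi(\kappa n)}\max_{0\le k<n}\|\Gamma_{k+1}\|\,\|\Gamma_k^{-1}\|.
\]
If $\nu\ge2$, then $\theta_n\le Ce^{-\psi(\kappa n)/3}$. If $\nu=1$, then $\|\Gamma_{k+1}\|\|\Gamma_k^{-1}\|=\|B_k\|/\|DA(f^kx)(y_k)\|$ is bounded. In both cases $\theta_n\to0$.

\emph{Step 3: an orbit over $p$ that stays in the charts.}
On sequences $v=(v_0,\dots,v_n)$ use the norm $\|v\|=\max_ie^{-2\eta i}|v_i|$. On the ball $\|v\|\le e^{-5\kappa n/2}$ we have $|v_i|\le e^{-2\kappa n}$ for all $i$. On this ball define $\mathcal T$ by
\begin{align*}
(\mathcal Tv)_0^-&=0,&(\mathcal Tv)_{i+1}^-&=B_i^-v_i^-+R_i^-(v_i),\\
(\mathcal Tv)_n^+&=0,&(\mathcal Tv)_i^+&=(B_i^+)^{-1}\big(v_{i+1}^+-R_i^+(v_i)\big)\qquad(0\le i<n).
\end{align*}
Its Lipschitz constant is at most
\[
\max\{e^{-2\eta}(e^\eta+\theta_n),\ e^{-\chi+\eta}(e^{2\eta}+\theta_n)\}\le e^{-\eta}+\theta_n\le e^{-\eta/2},
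\]
and $\|\mathcal T0\|\le e^{-3\kappa n}$. So $\mathcal T$ maps the ball into itself and has a fixed point. The fixed point satisfies $G_i(v_i)=v_{i+1}$ for $0\le i<n$.

\emph{Step 4: expansion.}
If $|w^-|\le|w^+|$, then $\tilde w=DG_i(v_i)w$ satisfies
\[
|\tilde w^+|\ge(e^{\chi-\eta}-\theta_n)|w|\ge e^{\chi/2}|w|\ge(e^\eta+\theta_n)|w|\ge|\tilde w^-|.
\]
So this cone is invariant and its vectors are expanded by $e^{\chi/2}$ at each step. Returning to $N$, we obtain
\[
\sup_y\|DA^n(p)(y)\|\ge C^{-1}e^{\chi n/2-2h(n)}\ge C^{-1}e^{(\chi/2-\kappa)n}.
\]
For large $n$ this contradicts \eqref{params} and \eqref{upper}.
\end{proof}

\section{The continuous solution: proof of Theorem \ref{A}(1)}\label{s:cont}

By Proposition~\ref{p:exp}, the Lipschitz constant of $A^n(x)$ is at most $Ce^{\lambda|n|/2}$. Suppose $\delta=d(x,f^nx)\le\delta_*$, and take $p,w$ from (H2). For $0\le i\le n$ put
\[
g_i=A^i(p)^{-1}A^i(w),\qquad g_i'=A^{n-i}(f^ix)A^i(w).
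\]
The distance $d_0$ is invariant under right composition with homeomorphisms. Therefore
\begin{align*}
d_0(g_{i+1},g_i)&\le Ce^{\lambda i/2}\,d_0(A(f^iw),A(f^ip))\le C\delta e^{-\lambda i/2},\\
d_0(g'_{i+1},g'_i)&\le Ce^{\lambda(n-i)/2}\,d_0(A(f^iw),A(f^ix))\le C\delta e^{-\lambda(n-i)/2}.
\end{align*}
We have $g_0=\id$ and $g_0'=A^n(x)$, and \eqref{P} gives $g_n=g_n'$. Summing, we get
\[
d_0(A^n(x),\id)\le C\,d(x,f^nx).
\]
This also holds when $d(x,f^nx)>\delta_*$, because $d_0$ is bounded.

It follows that $u(f^kx_*)=A^k(x_*)$, $k\ge0$, is well defined and Lipschitz on the forward orbit of $x_*$. It extends to a Lipschitz map $u\colon M\to(C(N,N),d_0)$ with $u(x_*)=\id$ and $u(fx)=A(x)\circ u(x)$. Each $u(x)$ is a uniform limit of surjections, so it is surjective.

To prove injectivity, fix $y\ne y'$ and put $\Delta(x)=|u(x)y-u(x)y'|$. This function is Lipschitz, and
\[
\Delta(x)\le Ce^{\lambda|n|/2}\Delta(f^nx)\qquad(n\in\Z).
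\]
Its zero set $Z$ is therefore invariant under $f^{\pm1}$. Suppose that $x\in Z$ and that $d(f^nx,f^nx')=O(e^{-\lambda|n|})$ as $n\to+\infty$ or as $n\to-\infty$. Then $\Delta(x')=O(e^{-\lambda|n|/2})$ along these $n$, so $x'\in Z$. By (H1), $Z$ is open. It misses the dense orbit of $x_*$, so it is empty. Hence every $u(x)$ is a homeomorphism. \qed

\section{Linear cocycles and differentiability}

In the next proposition $b^0(x)$ may be an idempotent other than $1$. This allows us to treat derivative cocycles on nontrivial tangent bundles.

\begin{proposition}\label{p:lin}
Let $\omega$ be Dini and let $\fB$ be a unital Banach algebra. Let $b^n\colon M\to\fB$, $n\in\Z$, satisfy
\[
b^{m+n}(x)=b^m(f^nx)\,b^n(x),\qquad\|b^0(x)\|=1,\qquad b^n(p)=b^0(p)\ \text{ if }f^np=p.
\]
Suppose that $b^{-1},b^0,b^1$ have modulus of continuity $C\omega$.
\begin{enumerate}
\item If $\Omega$ satisfies \eqref{Q}, then $\sup_{n,x}\|b^n(x)\|<\infty$.
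\item If $\sup_{n,x}\|b^n(x)\|<\infty$, then there is $U\colon M\to\fB$ with modulus $C\Omega$ such that $U(f^kx_*)=b^k(x_*)$ for all $k\ge0$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $n\ge0$ put $a_n=\log\sup_x\max(\|b^n(x)\|,\|b^{-n}(x)\|)$. This sequence is subadditive, and $a_0=0$. Also $a_n\ge0$, since $b^{-n}(f^nx)b^n(x)=b^0(x)$. Changing one factor at a time gives, for any $x,p$ and $n\ge1$,
\begin{equation}\label{tele}
\|b^n(x)-b^n(p)\|\le\sum_{i=0}^{n-1}e^{a_{n-1-i}+a_i}\,\|b^1(f^ix)-b^1(f^ip)\|.
\end{equation}

(1) Given $x,n,m$, take $p$ from Lemma~\ref{l:shadow}. Then $b^n(p)=b^{n-n'}(p)$ has norm at most $e^{a_{2m}+k_0a_1}$. By \eqref{omega},
\[
\sum_{i=0}^{n-1}\|b^1(f^ix)-b^1(f^ip)\|\le C\,\Omega(e^{-\lambda m})=:e^{-\Psi(m)}.
\]
We take $C$ large enough that the same estimate holds for $b^{-1}$ over $f^{-1}$. The function $\Psi$ is nondecreasing and unbounded, and $\sum\Psi(m)/m^2=\infty$ by hypothesis. Put $c_m=a_{2m}+k_0a_1+\log2$. From \eqref{tele} and its backward version,
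\begin{equation}\label{key}
e^{a_n}\le\tfrac12e^{c_m}+e^{-\Psi(m)}\max_{i+j=n-1}e^{a_i+a_j}\qquad(n\ge1,\ m\ge0).
\end{equation}
If $\Psi(m)\ge c_m+\log2$ for a single $m$, then \eqref{key} gives $a_n\le c_m$ for all $n$ by induction, and we are done.

Suppose instead that there is no such $m$, so that $a_{2m}\ge\Psi(m)-C$ for all $m$. For $n\ge4$, apply \eqref{key} with $m=\lfloor n/4\rfloor$. Either $a_n\le a_i+a_j-\Psi(m)+\log2$ for some $i+j=n-1$, or
\[
a_n\le c_m\le2a_{2m}-\Psi(m)+C.
\]
In both cases there are $0\le i,j<n$ with $i+j\le n$ such that
\begin{equation}\label{split}
a_n\le a_i+a_j-\varphi(n),\qquad\varphi(n):=\Psi(\lfloor n/4\rfloor)-C_1,
\end{equation}
where $C_1$ is a fixed constant.

Choose $n_0\ge4$ with $\varphi(n_0)>0$ and put $S(n)=\sum_{n_0\le k\le n}\varphi(k)/k^2$. Then $S(n)\to\infty$. Since $\varphi$ is nondecreasing and $i\sum_{k>i}k^{-2}\le1$,
\[
i\,(S(n)-S(i))\le\varphi(n)\qquad(0\le i<n,\ n\ge n_0).
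\]
We claim that $a_n\le n(a_1-S(n)/3)$ for all $n$. For $n<n_0$ this is subadditivity. For $n\ge n_0$, the induction hypothesis and \eqref{split} give
\[
0\le a_n\le(i+j)\big(a_1-S(n)/3\big)-\varphi(n)/3.
\]
Hence $a_1-S(n)/3>0$, and the claim follows from $i+j\le n$. But the claim contradicts $a_n\ge0$ once $S(n)>3a_1$. This proves (1).

(2) Suppose $\delta=d(x,f^nx)\le\delta_*$ and take $p$ from (H2). By \eqref{tele} and \eqref{omega}, $\|b^n(x)-b^n(p)\|\le C\Omega(\delta)$. Also $b^n(p)=b^0(p)$ is within $C\omega(\delta)$ of $b^0(x)$. Thus
\[
\|b^n(x)-b^0(x)\|\le C\,\Omega(d(x,f^nx)).
\]
By boundedness this holds for $\delta>\delta_*$ as well. For $x=f^kx_*$ we have
\[
b^{k+n}(x_*)-b^k(x_*)=(b^n(x)-b^0(x))\,b^k(x_*).
\]
So $U$ is well defined on the forward orbit of $x_*$ and has modulus $C\Omega$ there. It extends to $M$ by continuity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}(1)]
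Apply Proposition~\ref{p:lin} with $b^n=A^n$. By density, $U(fx)=A(x)U(x)$. Each $U(x)$ is a limit of invertible elements with bounded inverses, so it is invertible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}(2)]
Since $\omega\le\Omega$, part (1) of the theorem applies. Let $u$ be the solution from Section~\ref{s:cont}. Let $\fB$ be the algebra of continuous matrix-valued functions on $N$ with the supremum norm, and put
\[
b^n(x)(y)=DA^n(x)\big(u(x)y\big).
\]
The chain rule, \eqref{P}, \eqref{reg} and the Lipschitz continuity of $u$ give the standing hypotheses of Proposition~\ref{p:lin}. If $\Omega$ satisfies \eqref{Q}, the $b^n$ are therefore uniformly bounded.

They are also uniformly bounded if $\nu=1$. In that case, for fixed $y$, the function $\log\|b^n(x)(y)\|$ is an additive cocycle whose generator has modulus $C\omega$, uniformly in $y$. Take $p$ from Lemma~\ref{l:shadow} with $m=0$. By \eqref{omega}, $\log\|b^n(x)(y)\|$ differs by at most $C$ from $\log\|b^{n}(p)(y)\|=\log\|b^{n-n'}(p)(y)\|$. The last quantity has absolute value at most $k_0\log L$. This two-sided bound also covers negative $n$.

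In either case, take $U$ from Proposition~\ref{p:lin}(2). Since $u(x_*)=\id$, the diffeomorphism $u(f^kx_*)=A^k(x_*)$ has derivative $U(f^kx_*)$. If $f^{k_i}x_*\to x$, these diffeomorphisms converge uniformly to $u(x)$, and their derivatives converge uniformly to $U(x)$. So $u(x)$ is $C^1$ with derivative $U(x)$. The derivatives of the inverses are uniformly bounded, so $U(x)(y)$ is injective on $T_yN$. Thus the homeomorphism $u(x)$ is a $C^1$ diffeomorphism. The estimate for $d_1$ follows from those for $u$ and $U$.
\end{proof}

\section{A commutator, and the proof of Theorem \ref{Cthm}}

Call a vector field $X$ on $N$ \emph{$C^{1,\omega}$} if it is $C^1$ and $DX$ has modulus $C\omega$. In coordinates, its flow $\phi_s$ satisfies $\partial_sD\phi_s=(DX\circ\phi_s)D\phi_s$. So on bounded time intervals, $s\mapsto\phi_s$ is Lipschitz for $d_1$, and $D\phi_s$ has modulus $C\omega$ by Gronwall's inequality.

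Call a cocycle \emph{elementary} if it has the following form. There are finitely many $C^{1,\omega}$ vector fields $X_i$ and Lipschitz functions $g_i\colon M\to\R$ with disjoint closed supports. On the support of $g_i$, the map $A(x)$ is the time-$g_i(x)$ map of $X_i$. Elsewhere $A(x)=\id$.

An elementary cocycle is of class $(1,\omega)$, and so is $x\mapsto A(x)^{-1}$. Moreover, $A(x)A(x')^{-1}$ and $A(x')^{-1}A(x)$ are within $Cd(x,x')$ of the identity for $d_1$. So it is Lipschitz for each of the usual distances on $\Diff^1(N)$. Our examples in $\Diff^1(N)$ will be elementary.

Identify an open subset of $N$ with a ball about $0$ in $\R^\nu$. By rescaling, the ball may be as large as needed. All vector fields below have compact support in it. Let $T_t$ be the flow of a smooth field equal to the coordinate vector $e_1$ on $\{|y|\le2\}$.

\begin{lemma}\label{l:comm}
Let $J$ be a $\nu\times\nu$ matrix with $\|e^{sJ}\|\le1$ for $s\ge0$. Let $\delta_0\le1$ and $0<\delta_{j+1}\le\delta_j/4$, and put $\eps_j=\omega(\delta_j)$. There is a $C^{1,\omega}$ vector field $Y$, with flow $\Phi_s$, such that
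\[
P(t)=T_t\,\Phi_{-1}\,T_{-2t}\,\Phi_1\,T_t
\]
satisfies $P(0)=\id$, $P(-t)=P(t)^{-1}$, $d_0(P(t),\id)\le C|t|$, and
\begin{equation}\label{linear}
P(\delta_j)\,y=e^{\eps_jJ}y\qquad\text{for }|y|\le\delta_j/4.
\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta$ be a smooth radial function equal to $1$ on the unit ball and to $0$ outside the ball of radius $2$. Put $z_j=\delta_je_1$ and
\[
Y=\sum_jY_j,\qquad Y_j(y)=\eps_j\,\zeta\big(4(y-z_j)/\delta_j\big)\,J(y-z_j).
\]
The supports lie in the disjoint strips $\delta_j/2\le y_1\le3\delta_j/2$. We have $\|DY_j\|\le C\eps_j\to0$, so the series converges in $C^1$. Also $\|D^2Y_j\|\le C\eps_j/\delta_j$. By \eqref{omega},
\[
\|DY_j(y)-DY_j(y')\|\le C\omega(\delta_j)\min(1,|y-y'|/\delta_j)\le C\omega(|y-y'|).
\]
At most two indices $j$ contribute for a given pair $y,y'$. So $Y$ is $C^{1,\omega}$.

The first three properties of $P$ follow directly from its formula. The field $Y$ vanishes on $\{y_1\le0\}$. So for $|y|\le\delta_j/4$, with $y'=e^{\eps_jJ}y$, the five factors of $P(\delta_j)$ act by
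\[
y\mapsto z_j+y\mapsto z_j+y'\mapsto-z_j+y'\mapsto-z_j+y'\mapsto y'.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Cthm}]
Apply Lemma~\ref{l:comm} with $J=-I$ and $\delta_j=32^{-j}$. Since $\omega$ is not Dini, $\sum\eps_j=\infty$. Let $f$ be the shift on $\{0,1\}^\Z$, with $d(x,x')=2^{-\min\{|i|:x_i\ne x_i'\}}$.

Call an occurrence of the word $10000$ a \emph{syllable}. Syllables do not overlap. A \emph{run} is a maximal string of adjacent syllables. Suppose that a syllable is the $l$-th from the left and the $r$-th from the right in its run, where $l,r\in\{1,2,\dots,\infty\}$. Give it the parameter
\[
t=\delta_l\ \text{ if }l<r,\qquad t=-\delta_r\ \text{ if }r<l,\qquad t=0\ \text{ if }l=r.
\]
When coordinate $0$ of $x$ is the first, second, \dots, fifth letter of this syllable, let $A(x)$ be $T_t,\Phi_1,T_{-2t},\Phi_{-1},T_t$ respectively. When coordinate $0$ lies in no syllable, let $A(x)=\id$.

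Suppose that $x$ and $x'$ have a syllable starting at $0$ and agree on $[-5k,5k+4]$. Then their parameters are equal, or both have absolute value at most $\delta_{k+1}$. So the parameter is Lipschitz and $A$ is elementary.

Each syllable contributes $P(t)$ to the product along an orbit. The product over a finite run is the identity, because $P(-t)=P(t)^{-1}$. A periodic sequence either has only finite runs, or is one bi-infinite run with all parameters zero. Hence \eqref{P} holds.

Let $x=\cdots000.10000\,10000\cdots$. Then $A^{5n}(x)=P(\delta_n)\cdots P(\delta_1)$, and $f^{5n}x$ converges to a periodic point $p$. If $u$ is a continuous solution of \eqref{E}, then $A^{5n}(x)$ converges to the homeomorphism $g=u(p)u(x)^{-1}$, and $g(0)=0$.

Take $y$ with $|y|=\delta_k/4$ and put $y^{(n)}=A^{5n}(x)y$. By \eqref{linear}, $y^{(n)}=e^{-\eps_n}y^{(n-1)}$ whenever $|y^{(n-1)}|\le\delta_n/4$. This inequality holds for $1\le n\le k$. Since $g(y)\neq0$, it fails for a first index $m>k$. Then
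\[
|g(y)|\le|y^{(m-1)}|+C\sum_{n\ge m}\delta_n\le C'|y^{(m-1)}|\le C'e^{-(\eps_1+\dots+\eps_k)}|y|.
\]
Letting $k\to\infty$ shows that $g^{-1}$ is not Lipschitz. So $u(x)$ and $u(p)$ are not both bi-Lipschitz.
\end{proof}

\section{Sharpness of (Q): Theorems \ref{Bthm} and \ref{D}(2)}

Assume that $\omega$ does not satisfy \eqref{Q} and that $f$ has a horseshoe $\Lambda$ of period $q$.

\subsection{Towers}
Identify $f^q|_\Lambda$ with the square of the shift on $\{0,1\}^\Z$. Put $h_j=q2^j$ and
\[
\Lambda_j=\{\xi\in\Lambda:\ \xi_{2^k(2m+1)}\equiv m\ (\mathrm{mod}\ 2)\ \text{ for all }0\le k<j,\ m\in\Z\}.
\]
These are nonempty nested compact sets, and $\Lambda_0=\Lambda$. The map $f^{h_j}$ shifts coordinates by $2^{j+1}$, so it preserves $\Lambda_j$. Coordinate $2^j$ equals $0$ on $\Lambda_{j+1}$ and equals $1$ on $f^{h_j}\Lambda_{j+1}$.

Let $K\ge2$ be a Lipschitz constant for $f^{\pm1}$. Choose $c_0\in(0,1]$ smaller than the distances between the sets $f^i\Lambda$, $0\le i<q$, and smaller than the distance between any two points of $\Lambda$ that differ in coordinate $0$ or $1$. Then
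\[
\operatorname{dist}(\Lambda_{j+1},f^{h_j}\Lambda_{j+1})\ge c_0K^{-h_j}.
\]
Put $\rho=c_0K^{-2q}/4$, $\rho_j=\rho^{2^j}$ and $\delta_j=\rho_j^3$. Thus
\begin{equation}\label{rho}
\rho_{j+1}=\rho_j^2,\qquad\rho_jK^{2h_j}\le2^{-j}c_0/4.
\end{equation}

Let $V_j\subset U_j$ be the closed neighbourhoods of $\Lambda_j$ of radii $\rho_j$ and $2\rho_j$. Choose a $\rho_j^{-1}$-Lipschitz function $\beta_j\colon M\to[0,1]$ equal to $1$ on $V_j$ and to $0$ off $U_j$.

By \eqref{rho}, the sets $f^iU_0$, $0\le i<q$, are disjoint. Also, $U_{j+1}$ and $f^{h_j}U_{j+1}$ lie within $\rho_j$ of $\Lambda_{j+1}$ and $f^{h_j}\Lambda_{j+1}$ respectively. They are therefore disjoint subsets of $V_j$. By induction on $j$, the sets $f^iU_j$, $0\le i<h_j$, are disjoint.

A \emph{$j$-passage} of an orbit is a time interval of length $h_j$ at whose start the orbit is in $U_j$. Distinct $j$-passages are disjoint. A $(j+1)$-passage consists of two $j$-passages, its \emph{halves}, and both start in $V_j$. Consequently, any two passages are nested or disjoint.

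\subsection{The cocycle}
Let $J$ generate the rotations of the plane $\R^2\times\{0\}\subset\R^\nu$ and vanish on its orthogonal complement. Take $\eps_j=\omega(\delta_j)$, $\Phi_s$ and $P$ from Lemma~\ref{l:comm}. We have $|\log\eps_j|=\psi(3|\log\rho|2^j)$ and $\int_s^{2s}\psi(r)r^{-2}dr\ge\psi(s)/(2s)$. So the failure of \eqref{Q} gives
\begin{equation}\label{S}
S:=\sum_{j\ge0}2^{-j}|\log\sin\eps_j|<\infty.
\end{equation}
Fix $a\ge2S+3|\log\rho|+\log8$. Let $H_s$ be the flow of a smooth field equal to $(ay_1,-ay_2,0,\dots,0)$ on $\{|y|\le e^a\}$.

If a smooth volume is given, choose the chart so that this volume has constant density. The field $Y$ is divergence free, because $\zeta$ is radial and $J$ is antisymmetric. The generators of $T$ and $H$ can be taken of the form $(\partial_2g,-\partial_1g,0,\dots,0)$ with $g$ smooth and compactly supported. Then all three flows preserve the volume.

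Along a $0$-passage starting at $x$, put $s=\beta_0(x)$ and let the successive values of $A$ be
\[
H_s,\quad\underbrace{T_t,\Phi_s,T_{-2t},\Phi_{-s},T_t}_{\text{slot with parameter }t},\quad H_{-s},\quad\underbrace{T_{t'},\Phi_s,T_{-2t'},\Phi_{-s},T_{t'}}_{\text{slot with parameter }t'},\quad\id,\dots,\id.
\]
Outside $0$-passages put $A=\id$. A slot contributes the identity if its parameter is zero. If $s=1$, a slot with parameter $t$ contributes $P(t)$.

It remains to choose the parameters. A $j$-passage contains $2^{j+1}$ slots. Call the $2^j$-th one its \emph{middle slot}. This slot is the last slot of every smaller passage containing it. So a slot is the middle slot of at most one passage.

For each $(j+1)$-passage, starting at $x$ say, give the middle slots of its first and second halves the parameters $\delta_j\beta_{j+1}(x)$ and $-\delta_j\beta_{j+1}(x)$ respectively. Give all other slots the parameter zero.

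Let $m_j<h_j$ be the number of steps in a $j$-passage before its middle slot. The parameter of a slot starting at the point $x$ is then
\begin{equation}\label{tau}
\tau(x)=\sum_{j\ge0}\delta_j\,\sigma_j(x),\qquad\sigma_j=\beta_{j+1}\circ f^{-m_j}-\beta_{j+1}\circ f^{-m_j-h_j},
\end{equation}
and $\tau$ vanishes at points where no slot starts. By \eqref{rho}, the Lipschitz constant of $\sigma_j$ is at most $2K^{2h_j}\rho_j^{-2}\le2^{-j}/\delta_j$. Hence $\tau$ is Lipschitz. Thus $A$ is elementary, and so it is of class $(1,\omega)$.

Define diffeomorphisms by
\[
\cW_0=H_1,\qquad\cW_{j+1}=\cW_j^{-1}P(\delta_j)\,\cW_j.
\]

\begin{lemma}\label{l:P}
The cocycle $A$ satisfies \eqref{P}, and $A^{m_j}(x)=\cW_j$ for $x\in V_j$.
\end{lemma}

\begin{proof}
Attach two products to each passage: the product of the steps before its middle slot, and the product of the steps between its middle and last slots. We claim that these are inverse to each other, and that they equal $\cW_j$ and $\cW_j^{-1}$ for a $j$-passage starting in $V_j$.

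For $j=0$ the products are $H_s$ and $H_{-s}$, and the claim holds. Consider a $(j+1)$-passage starting at $x$, and put $t=\delta_j\beta_{j+1}(x)$. Its halves start in $V_j$, and all its $0$-passages have $s=1$. By induction, its two products are
\[
\cW_j^{-1}P(t)\cW_j\qquad\text{and}\qquad\cW_j^{-1}P(-t)\cW_j.
\]
These are inverse to each other, and $t=\delta_j$ if $x\in V_{j+1}$. This proves the claim.

Only middle slots of non-maximal passages can have nonzero parameters. So the middle and last slots of a maximal passage have parameter zero. By the claim, the product over a maximal passage is the identity.

The $h_j$ points of a $j$-passage are distinct, so an orbit of period $n$ has no $j$-passage with $h_j>n$. Its time axis therefore splits $n$-periodically into maximal passages and times at which $A=\id$. Thus $A^n=\id$ at some point of the orbit, and by conjugation at all its points.
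\end{proof}

\subsection{Growth and loss of equicontinuity}
Let $R_j\in\mathrm{SO}(2)$ be the rotation by $\eps_j$, and define matrices in $\mathrm{SL}(2,\R)$ by
\[
W_0=\operatorname{diag}(e^a,e^{-a}),\qquad W_{j+1}=W_j^{-1}R_jW_j.
\]
Write $W_j=O_1\Sigma O_2$, where $O_1,O_2\in\mathrm{SO}(2)$ and $\Sigma=\operatorname{diag}(\|W_j\|,\|W_j\|^{-1})$. Plane rotations commute, so $\|W_{j+1}\|=\|\Sigma^{-1}R_j\Sigma\|\ge\|W_j\|^2\sin\eps_j$. By \eqref{S} and the choice of $a$,
\begin{equation}\label{growth}
\|W_j\|\ge e^{2^j(a-S)},\qquad\|W_j\|\sin\eps_j\ge e^{2^j(a-2S)}\ge8/\delta_j.
\end{equation}

The map $P(\delta_j)$ is only known to be linear on a very small ball. Nevertheless, the matrices $W_j$ describe the maps $\cW_j$ at unit scale.

\begin{lemma}\label{l:unit}
If $v\in\R^2\times\{0\}$ satisfies $|v|\le1$ and $|W_jv|\le1$, then $\cW_j(v)=W_jv$.
\end{lemma}

\begin{proof}
For $j=0$ this follows from the definition of $H$. Assume it for $j$, and suppose that $v$ and $v'=W_{j+1}v$ have norm at most $1$. Put $w=W_jv$, so that $W_jv'=R_jw$.

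Let $e$ be a unit vector most expanded by $W_j^{-1}$. Since $\|W_j^{-1}\|=\|W_j\|$, we have $|W_j^{-1}z|\ge\|W_j\|\,|\langle z,e\rangle|$ for all $z\in\R^2$. Using $|\cos\theta|+|\cos(\theta+\eps_j)|\ge\sin\eps_j$, we obtain
\[
2\ge|v|+|v'|\ge\|W_j\|\big(|\langle w,e\rangle|+|\langle R_jw,e\rangle|\big)\ge\|W_j\|\,|w|\sin\eps_j.
\]
By \eqref{growth}, $|w|\le\delta_j/4$. So \eqref{linear} gives $P(\delta_j)w=R_jw$. The induction hypothesis applies to both $v$ and $v'$, and gives $\cW_j(v)=w$ and $\cW_j(v')=R_jw$. Hence $\cW_{j+1}(v)=v'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Bthm}]
We have shown that $A$ is of class $(1,\omega)$, preserves the volume, and satisfies \eqref{P}. Suppose that $u\colon M\to\Homeo(N)$ is a continuous solution of \eqref{E}. Then $(x,y)\mapsto(x,u(x)y)$ is a homeomorphism of the compact space $M\times N$. So the maps $A^n(x)=u(f^nx)u(x)^{-1}$, for $n\in\Z$ and $x\in M$, form an equicontinuous family. By Lemma~\ref{l:P}, this family contains every $\cW_j^{-1}$.

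Let $v_j$ be a unit vector with $|W_jv_j|=\|W_j\|^{-1}$. By Lemma~\ref{l:unit}, $\cW_j^{-1}$ fixes $0$ and sends $W_jv_j$ to $v_j$. Since $W_jv_j\to0$, this contradicts equicontinuity.

Finally, Lemma~\ref{l:unit} shows that $D\cW_j(0)$ restricts to $W_j$ on the plane. Since $m_j\to\infty$ and $m_j<q2^j$, \eqref{growth} gives
\[
\lim_{n\to\infty}\frac1n\log\sup\|DA^n\|\ge\frac{a-S}q.
\]
The number $a$ can be taken arbitrarily large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}(2)]
Use the same towers, and put $\tilde\eps_j=2^{-j}\omega(\delta_j)$. Replace $H_s$ by $\operatorname{diag}(e^{as},e^{-as})$. Replace the five steps of a slot starting at $x$ by the rotation through the angle $\tilde\tau(x)=\sum_j\tilde\eps_j\sigma_j(x)$, followed by four identity matrices. By \eqref{omega},
\[
|\tilde\tau(x)-\tilde\tau(x')|\le2\sum_j2^{-j}\omega(\delta_j)\min\big(1,d(x,x')/\delta_j\big)\le4\,\omega(d(x,x')).
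\]
So this $\mathrm{SL}(2,\R)$-cocycle has modulus $C\omega$. The proof of Lemma~\ref{l:P} applies with rotations in place of $P$. It gives \eqref{P}, and $A^{m_j}(x)=W_j$ for $x\in V_j$, where $R_j$ is now the rotation by $\tilde\eps_j$. The sum $S$ in \eqref{S} is still finite with $\tilde\eps_j$ in place of $\eps_j$. For $a>S$, the first inequality in \eqref{growth} gives exponential growth.
\end{proof}

\end{document}
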